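# Uniform boundedness of S-units and finite-rank groups in orbits of rational maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let φ be a rational function of degree d ≥ 2 over a field of characteristic zero, not of the form βz^{±d}. We prove that an orbit of φ contains at most C(d)^{r+1} elements of any multiplicative group of rank r. This proves the conjecture of Krieger, Levin, Scherr, Tucker, Yasufuku and Zieve on S-units in orbits, and extends it to all groups of finite rank.

## 1. Introduction

Write $\mathcal O_\varphi(\alpha)=\{\varphi^n(\alpha):n\ge0\}$. A map of degree $d$ is *monomial* if it has the form $\beta z^{\pm d}$. The rank of an abelian group $\Gamma$ is $\dim_{\mathbb Q}\Gamma\otimes\mathbb Q$.

Krieger, Levin, Scherr, Tucker, Yasufuku and Zieve proposed the following in 2014.

**Conjecture** ([K+, Conjecture 1.2]). Let $K$ be a number field and $S$ a set of $s$ places containing the archimedean ones. If $\varphi\in K(z)$ is non-monomial of degree $d\ge2$ and $\alpha\in\mathbb P^1(K)$, then the number of $S$-units in $\mathcal O_\varphi(\alpha)$ is bounded in terms of $s$ and $d$ alone.

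### Previous results

In [K+] the conjecture is proved for monic polynomials with $S$-integral coefficients and for some other special families. The general case is deduced there from the Bombieri–Lang conjecture.

For general maps, Silverman [Si93] proved finiteness of integral points in orbits, and Hsia–Silverman [HS] made this quantitative. The best such bound, for non-preperiodic $\alpha$, is Yap's [Y1]:
$$c(d)\,s(1+\log s)^6+\log_d^+\frac{h(\varphi)+1}{\hat h_\varphi(\alpha)}.$$
The last term is not uniform. Yap also obtained a bound for polynomials that depends in addition on the number of places of bad reduction [Y1], and a bound for small points of rational maps with the same dependence [Y2]. For finitely generated groups, [BCH] and [BOSS] give density and finiteness theorems for a fixed map.

### New results

**Theorem 1.** *For every $d\ge2$ there is a constant $C(d)$ with the following property. Let $F$ be a field of characteristic zero, let $\varphi\in F(z)$ be non-monomial of degree $d$, let $\alpha\in\mathbb P^1(F)$, and let $\Gamma\subset F^*$ be a subgroup of finite rank $r$. Then*
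$$\#\bigl(\mathcal O_\varphi(\alpha)\cap\Gamma\bigr)\le C(d)^{r+1}.$$

The $S$-units have rank $s-1$, so we obtain:

**Corollary 2.** *The conjecture holds, with the bound $C(d)^s$.*

The theorem goes beyond the conjecture, since it involves neither the degree of a number field nor a number of places. For example, an orbit in $\mathbb C$ meets any geometric progression in at most $C(d)^3$ points.

Monomial maps must be excluded. So must positive characteristic, since $\overline{\mathbb F}_p^{\,*}$ has rank zero. For a fixed map, Yap's dependence on $s$ is better than ours. We do not settle the companion conjecture [K+, Conjecture 1.1] about the full image $\varphi(K)$.

### Method

We start from the idea behind Ren's uniform bound for Zsigmondy sets [Ren], which has its roots in [Si93]. A close approach of the orbit to $0$ is pulled back by a fixed iterate $\varphi^N$, with $N$ so large that ramification is negligible. One then applies a quantitative Roth theorem whose number of exceptions does not depend on the map.

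Here the number of places is unbounded, and the preimage of $0$ being approximated at each place could vary from one return to the next. We show that it cannot vary during an exponentially long time. This forces the return times to $\Gamma$ to grow like a tower of exponentials (§4).

Next, sufficiently many such returns bound the height and the degree of the field of definition of $\varphi$ in terms of the return times (§6). Baker's theory then shows that later returns raise the rank (§§5 and 7). Points of small canonical height are treated in §3.

## 2. Preliminaries

Constants $c,C$, and the constants implied by $\ll$, are positive and depend only on $d$ unless indicated otherwise. Unnumbered constants may change from line to line.

### Heights

A *global field* $K$ will mean one of the following.

* A number field. Here $|\cdot|_v$ extends a standard absolute value of $\mathbb Q$, and $w_v=[K_v:\mathbb Q_v]/[K:\mathbb Q]$.
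* The function field of a curve over $\overline{\mathbb Q}$. Here $|x|_v=e^{-\operatorname{ord}_vx}$ and $w_v=1$.

Put $\langle f\rangle=\sum_vw_vf_v$. Let $\theta_v$ be $1$ for archimedean $v$ and $0$ otherwise, and put $\theta=\langle\theta_v\rangle\in\{0,1\}$. The norm $\|\cdot\|_v$ is the maximum of the absolute values of the coordinates or coefficients. Thus $h=\langle\log\|\cdot\|_v\rangle$ is the Weil height. For a rational map $\psi$ with homogeneous lift $\Psi=(\Psi_1,\Psi_2)$, put
$$h(\psi)=\langle\log\|\Psi\|_v\rangle,\qquad H_\psi=h(\psi)+\theta .$$

Let $\lambda_v(x,y)\ge0$ be minus the logarithm of the chordal distance on $\mathbb P^1(\mathbb C_v)$. Then
$$\lambda_v(z_0,z_j)\ge\min_{i<j}\lambda_v(z_i,z_{i+1})-\theta_v\log j, \tag{2.1}$$
$$\langle\lambda_v(x,y)\rangle\le h(x)+h(y)+\theta\qquad(x\ne y\in\mathbb P^1(K)). \tag{2.2}$$

An *error function* for $\psi$ is a family $E_v\ge\theta_v$, zero for almost all $v$, with $\langle E\rangle\ll H_\psi$. If $\deg\psi=D$, the standard resultant estimates [Si07, Chapters 2 and 3] give
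$$\bigl|\log\|\Psi(z)\|_v-\log\|\Psi\|_v-D\log\|z\|_v\bigr|\le E_v,\qquad
\lambda_v(\psi x,\psi y)\ge\lambda_v(x,y)-E_v. \tag{2.3}$$
Here one can take $E_v=c_D\bigl(\log^+(\|\Psi\|_v^{2D}/|\operatorname{Res}\Psi|_v)+\theta_v\bigr)$. By the product formula this is an error function, with constant depending on $D$.

For $\varphi$ of degree $d$, the canonical height $\hat h=\hat h_\varphi$ satisfies $\hat h\circ\varphi=d\,\hat h$, and
$$|\hat h-h|\ll H_\varphi,\qquad H_{\varphi^n}\ll_nH_\varphi. \tag{2.4}$$
In particular, iterated preimages of $0$ and $\infty$ have height $\ll H_\varphi$. For $\gamma\in K^*$ put $\varphi_\gamma(z)=\gamma^{-1}\varphi(\gamma z)$. Then
$$H_{\varphi_\gamma}\le H_\varphi+(d+1)h(\gamma),\qquad \hat h_{\varphi_\gamma}(x/\gamma)=\hat h_\varphi(x). \tag{2.5}$$

For $x\in K^*$ let $\ell(x)=(\log|x|_v)_v$. In the norm $\frac12\langle|\cdot|\rangle$, this vector has length $h(x)$. The *log-rank* of $X\subset K^*$ is the dimension of the real span of $\ell(X)$. It is at most the rank of the group generated by $X$. Over a function field it equals the rank modulo constants.

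We use two elementary facts.

* **Packing.** In an $r$-dimensional normed space, a $\delta$-separated subset of a ball of radius $R$ has at most $(1+2R/\delta)^r$ points. Hence the ball can be split into at most $(1+4R/\delta)^r$ sets of diameter at most $\delta$.
* **Supports.** Suppose that for every set of $j+1$ coordinates, a subspace of $\mathbb Q^l$ contains a nonzero vector supported in that set. Then the subspace has codimension at most $j$.

### Quoted theorems

For $\beta\in K$ put $L_\beta=X-\beta Y$, and put $L_\infty=Y$.

**(R) Quantitative Roth theorem.** Let $K$ be a number field, and let $\mathcal B\subset\mathbb P^1(K)$ consist of at most $R$ points, each of height at most $h_0$. Let $S$ be a finite set of places. For $v\in S$ fix $\beta_v\in\mathcal B$ and $c_v\ge0$, with $\sum_{v\in S}w_vc_v\ge3$. Then the number of $y\in\mathbb P^1(K)$ satisfying $h(y)\ge h_0+2$ and
$$\log\frac{\|y\|_v}{|L_{\beta_v}(y)|_v}\ge c_vh(y)\qquad\text{for all }v\in S$$
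is bounded in terms of $R$ alone.

This is [EF, Theorem 3.1] with $n=2$ and $\varepsilon=1$. One decreases the $c_v$ so that their weighted sum is $3$, and completes $L_{\beta_v}$ to a pair of determinant $\pm1$ by a coordinate form with exponent $0$.

**(T) Uniform toric Bogomolov theorem** [BZ]. An irreducible curve in $\mathbb G_m^2$ over $\overline{\mathbb Q}$ that is not a translate of a subtorus has at most $C$ points with $h(x)+h(y)\le c$. Here $c,C>0$ depend only on its degree.

**(D) Dobrowolski's bound** [Do], in a weak form. In a number field of degree $D$, a nonzero element that is not a root of unity has height at least $c/D^2$, with $c$ absolute. We also use the elementary fact that the field contains at most $2D^2$ roots of unity.

**(B) Arithmetic Bézout inequality** [KPS, §2.2]. Let $P\in\overline{\mathbb Q}^{\,k}$ be an isolated common zero of integer polynomials of degree at most $\Delta$, with coefficients of absolute value at most $e^\Delta$. Then $[\mathbb Q(P):\mathbb Q]\,(1+h(P))\le c(k)\Delta^{k+1}$.

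**(U) Unit equations.** Let $S$ be a finite set of non-archimedean places of a global field $L$. Suppose $t$ and $1-t$ are units at all non-archimedean places outside $S$.

* If $L$ is a function field of genus $g$, then $h(t)\le 2g+\#S$ [Ma].
* If $L$ is a number field and $X\ge2$ bounds $[L:\mathbb Q]$, $\log|\operatorname{disc}L|$ and $\sum_{\mathfrak p\in S}\log N\mathfrak p$, then $h(t)\le\exp(X^c)$ with $c$ absolute. This is a weak form of the main theorem of [BG], combined with the usual bound for the $S$-regulator.

## 3. Points of small canonical height

The first lemma is a uniform Bogomolov statement. Much more general theorems of this type over $\overline{\mathbb Q}$ are due to Ji–Yap [JY]. We prove the form we need directly, using the energy method of [FRL], [Fi] and [DKY].

**Lemma 3.** *There are $\varepsilon_0>0$ and $M_0$, depending only on $d$, with the following property. If $K$ is a global field and $\varphi\in K(z)$ is non-monomial of degree $d$ with $H_\varphi>0$, then fewer than $M_0$ points $z\in K$ satisfy $\max(h(z),\hat h(z))\le\varepsilon_0H_\varphi$.*

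*Proof.* Put $H=H_\varphi$. At an archimedean place, let $\sigma_{a,t}$ be the uniform probability measure on the circle $|z-a|=t$. At a non-archimedean place, let it be the Dirac mass at the Berkovich point of the disc $|z-a|\le t$. In both cases its logarithmic potential is $\log\max(|z-a|,t)$.

Let $\omega$ be the family $\omega_v=\sigma_{0,1}$. For $\psi$ of degree $D$, let $\omega_\psi=D^{-1}\psi^*\omega$. For families of probability measures with continuous potentials, equal to $\omega_v$ for almost all $v$, put
$$(\nu,\nu')=-\Bigl\langle\iint\log|z-u|_v\,d\nu_v(z)\,d\nu'_v(u)\Bigr\rangle .$$
This form is positive semidefinite on linear combinations of mass zero, where it is the Dirichlet energy of the potential ([FRL]; see [BR] for general valued fields). Write $\|\cdot\|$ for the resulting seminorm. Pulling back a potential by $\varphi$ multiplies its energy by $d$, so
$$\|\omega_{\varphi^{n+1}}-\omega_\varphi\|^2=d^{-1}\|\omega_{\varphi^n}-\omega\|^2. \tag{3.1}$$

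By Jensen's formula, the potential of $\omega_{\psi,v}$ is $D^{-1}\log(\|\Psi(z,1)\|_v/\|\Psi(1,0)\|_v)$. Take logarithmic absolute values in the identity
$$\operatorname{Res}(\Psi_1-a\Psi_2,\Psi_1-b\Psi_2)=\pm(a-b)^D\operatorname{Res}\Psi,$$
and integrate over $a$ and $b$ against $\omega_v$. This gives
$$\iint\log|z-u|_v\,d\omega_{\psi,v}\,d\omega_{\psi,v}=D^{-2}\log|\operatorname{Res}\Psi|_v-2D^{-1}\log\|\Psi(1,0)\|_v .$$
The product formula now yields
$$\|\nu-\omega_\psi\|^2=(\nu,\nu)+\frac2D\Bigl\langle\int\log\|\Psi(z,1)\|_v\,d\nu_v\Bigr\rangle. \tag{3.2}$$

*Lower bound.* Let $\Phi$ be a lift of $\varphi$, and put $\mathfrak m=\langle\int\log\|\Phi(z,1)\|_v\,d\omega_v\rangle$. By (3.2), $\|\omega-\omega_\varphi\|^2=2\mathfrak m/d$. The non-archimedean integrals equal $\log\|\Phi\|_v$. Mahler's bound for the coefficients of a polynomial therefore gives
$$\mathfrak m\ge h(\varphi)-\theta d\log2.$$

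Over a number field we also have
$$\mathfrak m\ge\limsup_{j\to\infty}\frac1j\sum_{\zeta^j=1}h(\varphi(\zeta))\ge c.$$
The first inequality holds place by place. The second follows from (T), because the graph of a non-monomial map is not a translate of a subtorus. Thus, over any global field,
$$\|\omega-\omega_\varphi\|^2\ge cH. \tag{3.3}$$

*Upper bound.* Fix $n\ge1$, and let $Z\subset K$ consist of $M$ points with $\max(h,\hat h)\le\varepsilon_0H$. Let $\psi$ range over $\mathrm{id}$, $\varphi^n$ and $\varphi^{n+1}$. For $|u-z|_v\le1$ we have
$$\|\Psi(u,1)-\Psi(z,1)\|_v\le C_n^{\theta_v}|u-z|_v\|\Psi\|_v\max(1,|z|_v)^D.$$
By (2.3) there is therefore an error function $E$, with $\langle E\rangle\ll_nH$, such that
$$|u-z|_v\le e^{-E_v}\ \Longrightarrow\ \log\|\Psi(u,1)\|_v\le\log\|\Psi(z,1)\|_v+d^{-n}\theta_v .$$

Put $\nu_v=M^{-1}\sum_{z\in Z}\sigma_{z,\exp(-E_v)}$. Consider the double integral of the logarithmic distance against the measures centred at $z$ and $z'$. It is at least $\log|z-z'|_v$ if $z\neq z'$, and equals $-E_v$ if $z=z'$. By the product formula, $(\nu,\nu)\le\langle E\rangle/M$.

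For each of the three maps and each $z\in Z$, we have $h(\psi z)/D\le(\varepsilon_0+Cd^{-n})H$ by (2.4). So (3.2) gives
$$\|\nu-\omega_\psi\|^2\le\eta H,\qquad\text{where }\eta=C_n/M+2\varepsilon_0+Cd^{-n}.$$
By the triangle inequality and (3.1),
$$\|\omega-\omega_\varphi\|\le\|\omega-\omega_{\varphi^{n+1}}\|+\|\omega_{\varphi^n}-\omega\|\le4\sqrt{\eta H}.$$
Choose $n$ large, then $M$ large and $\varepsilon_0$ small. This contradicts (3.3). ∎

**Proposition 4.** *There are $\varepsilon>0$ and a positive integer $C_1$, depending only on $d$, with the following property. Let $K$ and $\varphi$ be as in Lemma 3, and let $X\subset K^*\cap\mathcal O_\varphi(1)$ have log-rank at most $r$. Then at most $C_1^{r+1}$ points $x\in X$ satisfy $\hat h(x)\le\varepsilon H_\varphi$.*

*Proof.* Let $X'$ be the set of these points, and assume it is nonempty. Then $\hat h(1)\le\varepsilon H_\varphi$. For $\gamma\in K^*$, (2.4) and (2.5) give
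$$h(\gamma)=h(1/\gamma)\le\hat h_\varphi(1)+CH_{\varphi_\gamma},\qquad H_\varphi\le H_{\varphi_\gamma}+(d+1)h(\gamma).$$
If $\varepsilon\le1/(2d+2)$, it follows that $H_{\varphi_\gamma}\ge c_1H_\varphi$, with $c_1>0$ depending only on $d$. Require also that $\varepsilon\le c_1\varepsilon_0$.

Points of $X'$ have height $\ll H_\varphi$. By packing, $X'$ splits into at most $C^r$ classes, within each of which $h(x/x')\le c_1\varepsilon_0H_\varphi$. Fix $\gamma$ in a class. For every $x$ in that class, the point $x/\gamma$ satisfies the condition of Lemma 3 for $\varphi_\gamma$. So each class has fewer than $M_0$ elements. ∎

## 4. An exponential gap principle

**Proposition 5.** *Given $d$ and $\kappa>0$, there are integers $a_0,C_2$ with the following property. Let $K$ be a number field, let $\varphi\in K(z)$ be non-monomial of degree $d$ with $\hat h(1)\ge\kappa H_\varphi$, and let $\Gamma\subset K^*$ have rank at most $r$. For every integer $a\ge a_0$, at most $C_2^{r+1}$ integers $n\in[a,2^{a/3}]$ satisfy $\varphi^n(1)\in\Gamma$.*

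*Proof.* Put $x_n=\varphi^n(1)$. These points are distinct, since $\hat h(1)>0$.

**Step 1: pulling back.** The exceptional set of $\varphi$ is totally invariant and has at most two points. As $\varphi$ is non-monomial, it does not contain both $0$ and $\infty$. Conjugation by $1/z$ preserves the hypotheses and the return times, so we may assume that $0$ is not exceptional.

There are at most two totally ramified points. If three consecutive points of an orbit are totally ramified, they therefore contain a cycle of totally ramified points, and such a cycle is exceptional. Hence every zero of $\varphi^N$ has multiplicity at most
$$\rho=d^N(1-1/d)^{\lfloor N/3\rfloor}\ge1.$$
Fix $N=N(d)$ with $d^N\ge96\rho$. Enlarge $K$ so that all points of $\mathcal B=\varphi^{-N}(0)$ are $K$-rational.

There is an error function $E$ for $\varphi$ such that, at every place:

1. $\lambda_v(\varphi x,\varphi y)\ge\lambda_v(x,y)-E_v$ for all $x,y$;
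2. $\lambda_v(\beta,\beta')\le E_v$ for distinct $\beta,\beta'\in\mathcal B$;
3. $\log(\|y\|_v/|L_\beta(y)|_v)\ge\lambda_v(y,\beta)-E_v$ for all $y$ and all $\beta\in\mathcal B$;
4. $\max_{\beta\in\mathcal B}\lambda_v(y,\beta)\ge\rho^{-1}\lambda_v(\varphi^Ny,0)-E_v$ for all $y$.

The first three follow from (2.2), (2.3) and $h(\beta)\ll H_\varphi$. For the fourth, scale a lift $\Psi$ of $\varphi^N$ so that $\Psi_1=\prod L_\beta^{e_\beta}$. Then $\log\|\Psi\|_v\ge0$, $\langle\log\|\Psi\|_v\rangle\ll H_\varphi$, and
$$\lambda_v(\varphi^Ny,0)\le\sum_\beta e_\beta\lambda_v(y,\beta)+\log\|\Psi\|_v+C\theta_v .$$
If $\beta_0$ is nearest to $y$, then $\lambda_v(y,\beta)\le\lambda_v(\beta_0,\beta)+\theta_v$ for every other $\beta$. Since $e_{\beta_0}\le\rho$, property 4 follows after enlarging $E$.

**Step 2: returns with the same local profile.** Let $m=m(d)$ be an integer exceeding the bound in (R) for $R=d^N$. Put
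$$T=2^{a/3},\qquad A=\hat h(x_a)\ge\kappa2^aH_\varphi .$$
For $a_0$ large, $\frac12\hat h(x_n)\le h(x_n)\le2\hat h(x_n)$ for all $n\ge a$.

For each return time $n\in[a,T]$ define
$$f_n(v)=\frac{\log^+|1/x_n|_v}{h(x_n)},\qquad\text{so that }\langle f_n\rangle=1 .$$
Apply packing to the unit vectors $\ell(x_n)/h(x_n)$. The return times split into at most $C^r$ classes, within each of which $\langle|f_n-f_{n'}|\rangle\le1/(2m)$. It suffices to show that each class has fewer than $N+m$ elements.

Otherwise some class contains $n_0<n_1<\dots<n_m$ with $n_1-n_0\ge N$. Put $f=\min_{0\le i\le m}f_{n_i}$. Then $\langle f\rangle\ge1/2$. Define the finite set
$$S=\{v:\ f(v)A>40\rho T^2E_v\}.$$
The places outside $S$ contribute at most $40\rho T^2\langle E\rangle/A\ll\kappa^{-1}2^{-a/3}$ to $\langle f\rangle$. So for $a_0$ large,
$$\sum_{v\in S}w_vf(v)\ge\tfrac14. \tag{4.1}$$

**Step 3: the targets agree.** Put $y_i=x_{n_i-N}$ for $1\le i\le m$. Fix $v\in S$, and put $\Lambda=f(v)A/2>20\rho T^2E_v$. For $0\le i\le m$,
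$$\lambda_v(x_{n_i},0)\ge f(v)h(x_{n_i})\ge\Lambda .$$
By property 4, for each $i\geq 1$ there is $\beta_i\in\mathcal B$ with
$$\lambda_v(y_i,\beta_i)\ge\rho^{-1}f(v)h(x_{n_i})-E_v\ge\Lambda/\rho-E_v. \tag{4.2}$$
We claim that $\beta_i$ does not depend on $i$.

Let $p=n_i-n_0$ and $q=n_j-n_0$, where $i,j\ge1$. Then $N\le p,q\le T$. Both $x_{n_0}$ and $x_{n_0+p}$ are close to $0$, so (2.1) and property 1 give
$$\lambda_v(x_{n_0+s},x_{n_0+s+p})\ge\Lambda-(s+1)E_v\qquad(s\ge0).$$
The same holds with $q$ in place of $p$.

Move from the index $n_0+p-N$ up to $n_0+pq-N$ in steps of length $p$. Then move down to $n_0+q-N$ in steps of length $q$. There are at most $2T$ steps, and each has $0\le s\le T^2-1$. By (2.1),
$$\lambda_v(y_i,y_j)\ge\Lambda-T^2E_v-\theta_v\log(2T)\ge\Lambda-2T^2E_v .$$
Together with (4.2), this gives
$$\lambda_v(\beta_i,\beta_j)\ge\Lambda/\rho-4T^2E_v>E_v.$$
By property 2, $\beta_i=\beta_j$. Call this common point $\beta_v$.

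**Step 4: Roth's theorem.** We have $h(x_{n_i})\ge d^Nh(y_i)/4$. So for $v\in S$ and $1\le i\le m$, property 3 and (4.2) give
$$\log\frac{\|y_i\|_v}{|L_{\beta_v}(y_i)|_v}\ge\frac{f(v)h(x_{n_i})}{\rho}-2E_v\ge\frac{f(v)h(x_{n_i})}{2\rho}\ge12f(v)\,h(y_i).$$
By (4.1), the exponents $c_v=12f(v)$ have weighted sum at least $3$. For $a_0$ large, $h(y_i)\ge A/2\ge2+\max_{\beta\in\mathcal B}h(\beta)$. Thus $y_1,\dots,y_m$ are distinct solutions of a single system as in (R). This contradicts the choice of $m$. ∎

## 5. Heights of S-units in an orbit

**Lemma 6.** *Let $\varphi$ be non-monomial of degree $d$ over a global field $K$. Assume that the ratios of its coefficients generate $K$ over $\mathbb Q$ (number field case) or over $\overline{\mathbb Q}$ (function field case). Let $S$ be a finite set of non-archimedean places. Let $y\in\mathbb P^1(K)$, and suppose that $x=\varphi^2(y)$ lies in $K^*$ and is a unit at all non-archimedean places outside $S$.*

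*(a) If $K$ is a function field, then $\hat h(x)\ll\#S+H_\varphi^2$.*

*(b) If $K$ is a number field and $X\ge2$ bounds $[K:\mathbb Q]$, $H_\varphi$ and $\sum_{\mathfrak p\in S}\log N\mathfrak p$, then $\hat h(x)\le\exp(X^C)$.*

*Proof.* In both cases $H=H_\varphi\ge1$. As observed in [K+], the set $\varphi^{-2}\{0,\infty\}$ has at least three points. Indeed, if $\varphi^{-1}\{0,\infty\}$ has only two points, then $0$ and $\infty$ are the only critical values. One of those two points lies outside $\{0,\infty\}$, and so has $d$ preimages.

Choose distinct $\beta_1,\beta_2,\beta_3\in\varphi^{-2}\{0,\infty\}$, and put $L=K(\beta_1,\beta_2,\beta_3)$. Then $[L:K]\le d^6$, so passing to $L$ changes heights by at most a bounded factor.

Normalize one coefficient of $\varphi$ to be $1$. The coefficients and the finite $\beta_i$ then form a projective point of height $\ll H$ that generates $L$. In the function field case, $L$ is therefore the function field of a projective curve of degree $\ll H$, and has genus $\ll H^2$. In the number field case, Silverman's discriminant inequality [Si84, Theorem 2] gives $\log|\operatorname{disc}L|\ll[L:\mathbb Q]^2H$.

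Let $S_0$ be the set of non-archimedean places of $L$ where $\varphi$ has bad reduction or two of the $\beta_i$ have the same reduction. Apply (2.2), and the product formula for the resultant. In the function field case they give $\#S_0\ll H$. In the number field case they give $\sum_{\mathfrak p\in S_0}\log N\mathfrak p\ll[L:\mathbb Q]H$.

Let $\tau$ be the Möbius map sending $\beta_1,\beta_2,\beta_3$ to $0,1,\infty$. Then $h(\tau)\ll H$. At a non-archimedean place outside $S_0$ and not above $S$, the points $y,\beta_1,\beta_2,\beta_3$ have distinct reductions, because $x$ is a unit there. So the cross-ratios $t=\tau(y)$ and $1-t$ are units at that place. Since $\hat h(x)=d^2\hat h(y)\ll h(t)+H$, both claims follow from (U). ∎

## 6. Sparse returns bound the complexity of the map

Call a sequence of integers $n_1<\dots<n_m$ *sparse* if
$$n_1\ge\max(m,n_*)\qquad\text{and}\qquad n_{i+1}\ge\exp(n_i^2)\ \text{ for all }i<m.$$
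Here $n_*$ is a sufficiently large integer depending only on $d$. The constants in the estimates below do not depend on $n_*$.

Put $k=2d+1$, and regard the space of degree $d$ maps as an open subset of $\mathbb P^k$ over $\overline{\mathbb Q}$. Given a sparse sequence, define
$$\xi_i(\varphi)=\varphi^{n_i}(1).$$
Let $U$ be the Zariski open set of non-monomial maps for which $\xi_1,\dots,\xi_m$ are distinct and different from $0,\infty$.

Iterating the generic lift writes $\xi_i=P_i/Q_i$, where $P_i$ and $Q_i$ are integer forms of equal degree at most $d^{n_i}$, with no zeros on $U$. For each form, the sum of the absolute values of the coefficients is at most $(d+1)^{d^{n_i}}$. We write $\xi^a=\prod\xi_i^{a_i}$ and $|a|=\max|a_i|$. The degree of a subvariety of $U$ means the degree of its closure in $\mathbb P^k$.

**Lemma 7.** *Let $B\subset U$ be an irreducible curve, let $J\subset\{1,\dots,m\}$ be nonempty, and put $n=\max_{i\in J}n_i$. Suppose that the $\xi_i$ with $i\in J$ have rank at most $r$ modulo constants on $B$. Then the vectors $a\in\mathbb Z^J$ with $|a|\le\exp(Cn^3)$ and $\xi^a$ constant on $B$ span a subspace of $\mathbb Q^J$ of codimension at most $kr$.*

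*Proof.* Put $l=\#J\le n$ and $Q=((k+1)d^n)^k$. Any $k+1$ of these functions satisfy a nontrivial polynomial identity on $\mathbb P^k$ of degree at most $Q$ in each variable. Indeed, after denominators are cleared, the $(Q+1)^{k+1}$ monomials lie in a space of dimension at most $((k+1)Qd^n+1)^k<(Q+1)^{k+1}$.

Let $v$ be a place of $\overline{\mathbb Q}(B)$, and put $o_v=(\operatorname{ord}_v\xi_i)_{i\in J}$. In each of these identities, two distinct monomials must have the same order at $v$. Let $W_v$ be the span of the integer vectors $a$ with $|a|\le Q$ that are orthogonal to $o_v$. By the fact on supports, $W_v$ has codimension at most $k$.

Choose at most $r$ places whose vectors $o_v$ span all the others. Let $W$ be the intersection of the corresponding spaces $W_v$. It has codimension at most $kr$. For an integer vector $a\in W$, the function $\xi^a$ has order zero at every place, so it is constant on $B$.

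By Cramer's rule, each $W_v^\perp$ is spanned by integer vectors of size at most $(lQ)^l$. Applying it again, $W=(\sum W_v^\perp)^\perp$ is spanned by integer vectors of size at most $(l(lQ)^l)^l\le\exp(Cn^3)$. ∎

For $r\ge0$ define
$$l(r)=C_1^{kr+1}+kr+2,\qquad m(r)=k\,l(r).$$

**Proposition 8.** *For a sparse sequence of length $m(r)$, there is no irreducible curve in $U$ on which the $\xi_i$ have rank at most $r$ modulo constants.*

*Proof.* Suppose $B$ is such a curve. Its degree is not controlled, so we first find a curve of controlled degree with a similar property.

Split the indices into consecutive blocks $J_1,\dots,J_k$ of length $l=l(r)$. Put $V_0=U$. Given $V_{j-1}$, apply Lemma 7 to $J_j$, and impose on $V_{j-1}$ the equations $\xi^a=\xi^a|_B$ for the resulting vectors $a$. Let $V_j$ be an irreducible component of this locus that contains $B$. The equations have degree at most $\exp(Cn_{jl}^3)$, so Bézout's inequality gives
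$$\deg V_j\le\exp(Cn_{jl}^3).$$

The dimensions of $V_0\supset\dots\supset V_k$ all lie between $1$ and $k$. Hence $V_j=V_{j-1}$ for some $j$. Let $p_1<\dots<p_l$ be the terms of the sequence in block $J_j$. Take a component of a general linear section to obtain an irreducible curve $B'\subset V_{j-1}$. By sparseness,
$$\deg B'\le\deg V_{j-1}\le\exp\bigl(C(\log p_1)^{3/2}\bigr)\le2^{p_1}.$$
This also holds for $j=1$, since $\deg V_0=1$.

Let $\varphi$ be the tautological map over $K=\overline{\mathbb Q}(B')$. It is non-monomial, and $H=H_\varphi=\deg B'$. The points $z_i=\varphi^{p_i}(1)$ are distinct elements of $K^*$. They have log-rank at most $kr$, because $B'\subset V_j$. Put $M=C_1^{kr+1}$. Canonical height is nondecreasing along an orbit, so Proposition 4 gives $\hat h(z_i)>\varepsilon H$ for $i\ge M+1$.

Let $i\ge M+2$, and let $S$ be the set of zeros and poles of $z_1,\dots,z_{i-1}$. Then
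$$\#S\le2\sum_{t<i}h(z_t)\ll l\,\hat h(z_{i-1}).$$
If $z_i$ had no zero or pole outside $S$, Lemma 6(a) would give
$$d^{\,p_i-p_{i-1}}=\frac{\hat h(z_i)}{\hat h(z_{i-1})}\ll l+H\ll2^{p_1}.$$
This is impossible for large $n_*$, because $p_i-p_{i-1}\ge2p_1$.

So each of $z_{M+2},\dots,z_l$ has a zero or pole at which all its predecessors are units. These $kr+1$ functions are therefore multiplicatively independent modulo constants. This contradicts the bound $kr$ on the log-rank. ∎

The next argument combines Dobrowolski's bound with Bézout's theorem, following an idea of Bombieri, Masser and Zannier [BMZ].

**Proposition 9.** *Let $r\ge0$, $q=(r+1)(4k+5)$ and $m=m(q)$. Let $n_1<\dots<n_m$ be sparse, and let $\varphi\in U(\overline{\mathbb Q})$ have field of definition $K$. If the numbers $\xi_i(\varphi)$ generate a group of rank at most $r$, then*
$$[K:\mathbb Q]\,H_\varphi\le\exp(Cn_m).$$

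*Proof.* Put $n=n_m\ge q$, $D=[K:\mathbb Q]$ and $Y=DH_\varphi$. The numbers $\xi_i(\varphi)$ lie in $K^*$ and have height $\ll d^nH_\varphi$.

Fix any $q$ indices and an integer $A\ge1$. Consider the products $\xi^a(\varphi)$, where $a$ is supported on these indices and has entries in $\{0,\dots,A\}$. They have height $\ll qAd^nH_\varphi$. By (D), their distinct images under $\ell$ are $c/D^2$-separated, and the kernel of $\ell$ has at most $2D^2$ elements. By packing, the number of distinct products is at most
$$2D^2\bigl(1+CqAd^nH_\varphi D^2\bigr)^r\le(AW)^{r+1},\qquad\text{where }W=C'qd^nY^2 .$$

Take $A=\lceil W^{1/(4k+4)}\rceil$. Then $(A+1)^q>(AW)^{r+1}$, so two of the products coincide. Thus every set of $q$ indices supports a relation $\xi^a(\varphi)=1$ with $0<|a|\le A$.

These vectors $a$ span a subspace of $\mathbb Q^m$ of codimension less than $q$. By Proposition 8, applied with rank $q$, the equations $\xi^a=1$ have no curve of solutions in $U$. So $\varphi$ is an isolated solution.

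Clear denominators and pass to a standard affine chart containing $\varphi$. The equations become integer polynomials whose degrees, and the logarithms of whose coefficients, are $\ll qAd^n$. By (B),
$$Y\ll(qAd^n)^{k+1}\ll(qd^n)^{k+1}W^{1/4}\ll(qd^n)^{k+2}\,Y^{1/2}.$$
Since $q\le n$, this gives $Y\le\exp(Cn)$. ∎

## 7. Proof of Theorem 1

**Reduction to a number field.** It suffices to bound the size of an arbitrary nonempty finite set $X\subset\mathcal O_\varphi(\alpha)\cap\Gamma$. Replace $\alpha$ by the first point of $X$ in the orbit, and then replace $(\varphi,\alpha,X)$ by $(\varphi_\alpha,1,X/\alpha)$. We may thus assume $\alpha=1$.

Let $R\subset F$ be the $\mathbb Q$-algebra generated by the following elements and their inverses:

* the nonzero coefficients and the resultant of a lift of $\varphi$;
* the elements of $X$ and their nonzero differences.

Since $R$ is finitely generated, there is a homomorphism $R\to\overline{\mathbb Q}$. It sends $\varphi$ to a non-monomial map of degree $d$, and it sends $X$ injectively into the orbit of $1$ under that map. Multiplicative relations are preserved, so the image of $X$ generates a group of rank at most $r$. We may therefore assume that $F$ is a number field.

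**Removing the small points.** By Proposition 4, at most $C_1^{r+1}$ points of $\mathcal O_\varphi(1)\cap\Gamma$ have $\hat h\le\varepsilon H_\varphi$. If there are no others, we are done. Otherwise let $\gamma$ be the first of the others in the orbit. By (2.4) and (2.5),
$$H_{\varphi_\gamma}\ll\hat h_\varphi(\gamma)=\hat h_{\varphi_\gamma}(1).$$
Replacing $\varphi$ by $\varphi_\gamma$, it remains to treat the case $\hat h(1)\ge\kappa H_\varphi$, where $\kappa>0$ depends only on $d$.

Let $K$ now be the field of definition of $\varphi$, and replace $\Gamma$ by $\Gamma\cap K^*$. Put $x_n=\varphi^n(1)$. Let $t_1<t_2<\cdots$ be the integers $n\geq 0$ with $x_n\in\Gamma$.

**Extracting a sparse sequence.** Put $G=C_2^{r+1}$. By Proposition 5, $t_{i+G}>2^{t_i/3}$ whenever $t_i\ge a_0$ and $t_{i+G}$ exists. Applying this twice, with $n_*$ large, gives
$$t_{i+2G}\ge\exp(t_i^2)\qquad\text{whenever }t_i\ge n_*\text{ and }t_{i+2G}\text{ exists}.$$

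Let $m$ be as in Proposition 9, and put $m'=m+r+1$. Then $m'\le C^{r+1}$. Suppose that the number of return times exceeds
$$n_*+m'+2Gm'. \tag{7.1}$$
Discard the first $n_*+m'$ of them, and take every $2G$-th of the rest. This produces a sparse sequence of return times $n_1<\dots<n_{m'}$. The points $x_{n_i}$ are distinct, because $\hat h(1)>0$. Proposition 9, applied to the first $m$ terms, gives
$$[K:\mathbb Q]\,H_\varphi\le\exp(Cn_m).$$

**The remaining terms raise the rank.** Let $m<j\le m'$. Let $S$ be the set of primes of $K$ at which some $x_{n_i}$ with $i<j$ is not a unit. Then
$$\sum_{\mathfrak p\in S}\log N\mathfrak p\le2[K:\mathbb Q]\sum_{i<j}h(x_{n_i})\le\exp(Cn_{j-1}).$$
If $x_{n_j}$ were a unit at every prime outside $S$, Lemma 6(b) would give
$$\kappa d^{\,n_j}\le\hat h(x_{n_j})\le\exp\bigl(\exp(Cn_{j-1})\bigr).$$
For large $n_*$ this contradicts $n_j\ge\exp(n_{j-1}^2)$.

So each of $x_{n_{m+1}},\dots,x_{n_{m+r+1}}$ has nonzero valuation at a prime where all its predecessors in the sparse sequence are units. These $r+1$ elements of $\Gamma$ are multiplicatively independent, which is impossible.

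The number of return times is therefore at most (7.1). Adding the at most $C_1^{r+1}$ small points gives a bound of the form $C(d)^{r+1}$. ∎
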